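\documentclass[12pt,notitlepage]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newcommand{\mz}{\mathbb Z}
\newcommand{\mq}{\mathbb Q}
\newcommand{\mr}{\mathbb R}
\newcommand{\mh}{\mathbb H}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfd}{\mathsf d}
\newcommand{\fam}{\sideset{}{^\flat}\sum}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\vol}{vol}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{The sixth moment of holomorphic Hecke eigenforms at a point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a point $z$ of the modular surface or of a compact Shimura curve. We bound the sixth moment of the values $y^{k/2}|f(z)|$, where $f$ runs over the $L^2$-normalized Hecke eigenforms of weight $k\le K$, by $K^{2+\varepsilon}$. The bound is sharp, and it is uniform for $z$ in compact sets. Sharp pointwise bounds were previously known up to the fourth moment. We prove a similar result in the level aspect for $\Gamma_1(q)$. At CM points we deduce a Lindel\"of-on-average bound for the cubic moment of a family of Rankin-Selberg $L$-functions.
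\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the values that holomorphic Hecke eigenforms on an arithmetic hyperbolic surface take at one given point. Let $f$ have weight $k$, and scale $F(z)=y^{k/2}f(z)$ to have mean square $1$. The random wave model predicts that $F(z)$ is essentially bounded away from the cusps, so that every moment of $|F(z)|$ over a family should be about as large as the family itself. Moments integrated over the surface have been studied in \cite{BKY}, \cite{Khan}, \cite{GL}. A bound at each point is more demanding, since it must also hold at and near CM points and closed geodesics, where the values of $F$ have arithmetic meaning.

The second moment at a point is the Bergman kernel. Khayutin and Steiner \cite{KS} bounded the fourth moment sharply, by recognizing it as the norm of a theta function and applying Parseval's formula. Their method was developed further in \cite{KNS} and \cite{St}. As far as we know, no higher moment has been bounded sharply at a general point, even with an additional average over the weight. Here we do this for the sixth moment.

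\section{Notation}
We refer to Chapters 5 and 6 of \cite{Mi} for the background. Let $\mathfrak B\subset M_2(\mr)$ be an indefinite quaternion algebra over $\mq$ of reduced discriminant $D$, and fix a maximal order $\mathcal O$. We allow $D=1$, in which case $\mathcal O=M_2(\mz)$. Write $\nr$, $\tr$ and $\alpha\mapsto\bar\alpha$ for the reduced norm, trace and conjugation. Put $\langle\alpha,\beta\rangle=\tr(\alpha\bar\beta)=\nr(\alpha+\beta)-\nr\alpha-\nr\beta$.

Let $q$ be either $1$ or an odd prime not dividing $D$. Identify $\mathcal O/q\mathcal O$ with $M_2(\mz/q\mz)$, and let $R\subset\mathcal O$ consist of the elements that are upper triangular modulo $q$. The diagonal entries give ring homomorphisms $\sfa,\sfd:R\to\mz/q\mz$, with
\begin{equation}\label{eq:modq}
\nr\alpha\equiv\sfa(\alpha)\sfd(\alpha),\qquad \langle\alpha,\beta\rangle\equiv\sfa(\alpha)\sfd(\beta)+\sfd(\alpha)\sfa(\beta)\pmod q.
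\end{equation}
Let $J=\ker\sfa\cap\ker\sfd$, so that $J=R=\mathcal O$ when $q=1$. Let $R_0$ be the set of elements of $R$ of trace zero, and $R(n)$ the set of those of norm $n$. Put $\Gamma=R(1)$. Then $\vol(\Gamma\backslash\mh)\asymp q$.

For a character $\chi$ modulo $q$, let $S_k(\chi)$ be the space of holomorphic cusp forms with $f|_k\gamma=\chi(\sfd(\gamma))f$ for $\gamma\in\Gamma$. Here $f|_k\gamma=(\nr\gamma)^{k/2}j(\gamma,z)^{-k}f(\gamma z)$. For $(n,q)=1$ the Hecke operators are
\begin{equation}
T_nf=n^{-1/2}\sum_{\gamma\in\Gamma\backslash R(n)}\chi(\sfa(\gamma))\,f|_k\gamma.
\end{equation}
Let $\mathcal B_k(\chi)$ be a basis of simultaneous eigenforms, orthonormal for the hyperbolic \emph{probability} measure. We write $\mathcal B_k$ if $q=1$, and we always put $F(z)=y^{k/2}f(z)$. The eigenvalues satisfy
\begin{equation}\label{eq:Hecke}
\overline{\lambda_f(n)}=\overline{\chi(n)}\lambda_f(n),\qquad
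\lambda_f(m)\lambda_f(n)=\sum_{\substack{e\mid(m,n)\\(e,D)=1}}\chi(e)\lambda_f\Big(\frac{mn}{e^2}\Big).
\end{equation}

Given $z=x+iy$, let $g=\left(\begin{smallmatrix}y&x\\0&1\end{smallmatrix}\right)$. For $\alpha\in\mathfrak B$ write $g^{-1}\alpha g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ and set
\[
u(\alpha)=\frac{a+d+i(c-b)}2,\qquad v(\alpha)=\frac{a-d+i(b+c)}2,\qquad \|\alpha\|=|u(\alpha)|+|v(\alpha)|.
\]
In these coordinates $\tr=2\operatorname{Re}u$ and $\nr=|u|^2-|v|^2$, and
\begin{equation}\label{eq:product}
u(\alpha\beta)=u(\alpha)u(\beta)+v(\alpha)\overline{v(\beta)},\qquad
v(\alpha\beta)=u(\alpha)v(\beta)+v(\alpha)\overline{u(\beta)}.
\end{equation}
Applying $T_n$ to the Bergman kernel gives the pre-trace formula: for $k\ge3$ and $(n,q)=1$,
\begin{equation}\label{eq:pretrace}
\theta(n):=\sum_{f\in\mathcal B_k(\chi)}\lambda_f(n)|F(z)|^2
=\frac{(k-1)\vol(\Gamma\backslash\mh)}{8\pi\sqrt n}\sum_{\gamma\in R(n)}\chi(\sfa(\gamma))\Big(\frac{\sqrt n}{u(\gamma)}\Big)^k.
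\end{equation}
Both sides vanish if $\chi(-1)\ne(-1)^k$.

Finally, put $\hgt(z)=1$ if $D>1$. If $D=1$, put $\hgt(z)=1+q\max_{\sigma\in\Gamma^+}\operatorname{Im}\sigma z$, where $\Gamma^+$ is generated by $\Gamma_0(q)$ and the Fricke involution. Nonzero nilpotent elements exist only when $D=1$. The group $\Gamma^+$ normalizes $R$ and is transitive on $\mathbb P^1(\mq)$, so the nilpotent elements of $R$ have the form $\sigma^{-1}\left(\begin{smallmatrix}0&m\\0&0\end{smallmatrix}\right)\sigma$ with $m\in\mz$. Such an element has $|u|=|v|=|m|/(2\operatorname{Im}\sigma z)$. Therefore
\begin{equation}\label{eq:nilpotent}
|u(\alpha)|=|v(\alpha)|\ge \frac{q}{2\hgt(z)}\qquad\text{if $0\ne\alpha\in R$ is nilpotent.}
\end{equation}
An element that is not nilpotent has nonzero norm or trace, and norms of elements of $J$ are divisible by $q$. Hence
\begin{equation}\label{eq:spacing}
\|\alpha\|\gg\frac1{\hgt(z)}\quad(0\ne\alpha\in R),\qquad
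\|\alpha\|\gg\frac{\sqrt q}{\hgt(z)}\quad(0\neq\alpha\in J\cap R_0).
\end{equation}

\section{Main results}
In the weight aspect we prove
\begin{theorem}\label{thm:weight}
Let $q=1$. There is an absolute constant $A$ such that, for all $z\in\mh$,
\begin{equation}\label{eq:weight}
\sum_{k\le K}\ \sum_{f\in\mathcal B_k}|F(z)|^6\ll_{D,\varepsilon}K^{2+\varepsilon}\hgt(z)^A.
\end{equation}
\end{theorem}
The family has $\asymp K^2$ members, and \eqref{eq:pretrace} with H\"older's inequality shows that the exponent $2$ cannot be lowered at any point. On a Shimura curve the bound is completely uniform. On the modular surface some dependence on $\hgt(z)$ is necessary, because of the large values near $y=k/4\pi$ found by Xia \cite{Xia}.

Khayutin and Steiner \cite{KS} proved that $\sum_{f\in\mathcal B_k}|F(z)|^4\ll k^{1+\varepsilon}$ on compact sets. This gives $F(z)\ll k^{1/4+\varepsilon}$, and hence \eqref{eq:weight} with $K^{5/2+\varepsilon}$ in place of $K^{2+\varepsilon}$. Our argument needs the average over $k$, so it does not improve their bound for an individual form.

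The same proof works with the character in the role of the weight.
\begin{theorem}\label{thm:level}
There are absolute constants $A$ and $k_0$ such that, for $k\ge k_0$, odd primes $q\nmid D$, and all $z\in\mh$,
\begin{equation}
\sum_{\substack{\chi\bmod q\\ \chi\ne\chi_0}}\ \sum_{f\in\mathcal B_k(\chi)}|F(z)|^6\ll_{D,k,\varepsilon}q^{2+\varepsilon}\hgt(z)^A.
\end{equation}
\end{theorem}
This family has $\asymp q^2$ members. For $D=1$ it consists of the newforms on $\Gamma_1(q)$ with nontrivial character, and $\hgt(z)\le q^\varepsilon$ outside a proportion $O(q^{-\varepsilon})$ of the surface.

No Diophantine condition is imposed on $z$, so we may take it to be a CM point. Let $E$ be an imaginary quadratic field. Let $\Psi_k$ be the set of its Hecke characters of conductor $1$ with $\psi((\alpha))=(\alpha/|\alpha|)^k$, and let $\Theta_\psi$ be the theta series of weight $k+1$ attached to $\psi$.
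\begin{corollary}\label{cor:CM}
With $f$ running over the Hecke eigenforms for $SL(2,\mz)$, we have
\begin{equation}
\sum_{k\le K}\ \sum_{\psi\in\Psi_k}\ \sum_{f\in\mathcal B_k}L(f\times\Theta_\psi,\tfrac12)^3\ll_{E,\varepsilon}K^{2+\varepsilon}.
\end{equation}
\end{corollary}
These $L$-functions have degree $4$ but conductor only $k^2$. The corresponding result for the split algebra $\mq\times\mq$ is Young's bound \cite{Y} for the sixth moment of the values $L(u_j,\frac12+it_j)$ attached to Maass forms. He also combines a drop in the conductor with a full spectral average, but works with the Kuznetsov and Voronoi formulas.

We may also integrate our bounds against any measure, such as arc length on a curve.
\begin{corollary}\label{cor:norms}
Let $\eta>0$.
\begin{enumerate}
\item Let $q=1$, and let $\mu$ be any probability measure supported on a fixed compact subset of $\mh$. Then $\|F\|_{L^6(\mu)}\le K^\eta$ for all but $O(K^{2-6\eta+\varepsilon})$ of the forms of weight at most $K$, uniformly in $\mu$.
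\item Let $D>1$. Then $\|F\|_\infty\le q^{1/6+\eta}$ for all but $O(q^{2-6\eta+\varepsilon})$ of the forms in Theorem \ref{thm:level}.
\end{enumerate}
\end{corollary}
The second part may be compared with the bound $q^{1/4+\varepsilon}$ of \cite{KNS}, which holds for every newform with trivial character.

We outline the proof for $q=1$. As in \cite{KS}, the numbers $\theta(n)$ are the Fourier coefficients of a modular form whose spectral coefficients are the $|F(z)|^2$. We use this to write $|F(z)|^2$ as a linear form in the $\lambda_f(n)$ of length $K^{1+\varepsilon}$. Doing so for two of the three factors of $|F(z)|^6$ leads to a count of triples $\gamma_1,\gamma_2,\gamma_3\in R$ with $\nr\gamma_3=\nr(\gamma_1\gamma_2)$. The sum over $k$ forces $\delta=\gamma_3-\gamma_1\gamma_2$ to be small. There are then about $K^2$ choices for $\delta$ and the trace-free parts of $\gamma_1,\gamma_2$. The norm equation has degree one in each of $\tr\gamma_1$ and $\tr\gamma_2$, and it typically has $O(K^\varepsilon)$ solutions. Most of the work goes into the atypical cases and into the divisor $e$ in \eqref{eq:Hecke}.

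Implied constants may depend on $D$ and $\varepsilon$, and the value of $\varepsilon>0$ need not be the same at each occurrence.

\section{Approximate functional equation}
We prove the two theorems together. Fix a smooth $h\ge0$, supported in $(\frac12,3)$ and equal to $1$ on $[1,2]$. There are two cases.
\begin{itemize}
\item In the \emph{weight case}, $q=1$, $K$ is large, and $\sum^\flat$ means $\sum_{k\in\mz}h(k/K)$.
\item In the \emph{level case}, $K=1$, $k\ge k_0$ is fixed, and $\sum^\flat$ means $\sum_{\chi\bmod q}$. Constants may then depend on $k$.
\end{itemize}
In both cases we put $M=qK$.

\begin{lemma}\label{lemma:AFE}
There are coefficients $c_n(t)\ll1$, independent of $k$, $\chi$ and $f$, such that for $\chi$ primitive modulo $q$ and $f\in\mathcal B_k(\chi)$,
\begin{equation}\label{eq:AFE}
|F(z)|^2\ll M^{-1+\varepsilon}\Big(\theta(1)+\int_{-\infty}^\infty\Big|\sum_{\substack{n\le M^{1+\varepsilon}\\(n,q)=1}}c_n(t)\overline{\theta(n)}\lambda_f(n)\Big|\exp(-t^2/2)\,dt\Big).
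\end{equation}
\end{lemma}

\begin{proof}
We use the following standard facts. By the Jacquet-Langlands correspondence \cite{JL}, each $f\in\mathcal B_k(\chi)$ corresponds to a newform $\phi_f=\sum\lambda_f(n)n^{(k-1)/2}\exp(2\pi inw)$ of weight $k$, level $Dq$ and character $\chi$. Distinct $f$ give orthogonal $\phi_f$. By \cite{HL},
\begin{equation}\label{eq:HL}
\omega_f:=\frac{(4\pi)^{k-1}}{\Gamma(k)}\int_{\Gamma_0(Dq)\backslash\mh}(\operatorname{Im}w)^k|\phi_f(w)|^2\,d\vol(w)\gg qM^{-\varepsilon}.
\end{equation}
For $\ell\mid Dq$ let $W_\ell$ be an Atkin-Lehner matrix, and write the $n$-th Fourier coefficient of $\phi_f|_kW_\ell$ as $\lambda_{f,\ell}(n)n^{(k-1)/2}$. By \cite{AL}, $\phi_f|_kW_\ell$ is a newform times a number of modulus $1$, so $|\lambda_{f,\ell}(n)|\le d(n)$ by Deligne's bound. If $\ell\mid D$, then this newform is $\phi_f$, and the number is $\sqrt\ell\,\overline{\lambda_f(\ell)}$ up to a factor independent of $f$. Since $\lambda_f(\ell)^2=\chi(\ell)/\ell$, it follows that
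\begin{equation}\label{eq:AL}
\lambda_{f,\ell}(n)\overline{\lambda_{f',\ell}(n)}=\ell\,\lambda_f(\ell n)\overline{\lambda_{f'}(\ell n)}\qquad(\ell\mid D,\ f,f'\in\mathcal B_k(\chi)).
\end{equation}

Let $E(w,s)$ be the Eisenstein series for $SL(2,\mz)$, and put
\[
G(s)=2(2s-1)\exp(s^2-s)\pi^{-s}\Gamma(s)\zeta(2s).
\]
Then $G(s)E(w,s)$ is odd under $s\mapsto1-s$. Its only poles are at $0$ and $1$, each with residue $1$. Shifting the contour gives
\begin{equation}\label{eq:unity}
1=\frac1{2\pi i}\int_{(2)}G(s)E(qw,s)\,ds.
\end{equation}
Let $E_\infty$ be the Eisenstein series for $\Gamma_0(Dq)$ at infinity. Then
\[
E(qw,s)=\sum_{\ell\mid Dq}(\ell^*)^sE_\infty(W_\ell w,s),\qquad \ell^*=\frac{\ell q}{(\ell,q)^2}.
\]
Insert \eqref{eq:unity} into the inner product of $\phi_f$ and $\phi_{f'}$, and unfold. The result is
\begin{equation}\label{eq:orth}
\mathbf 1_{f=f'}\,\omega_f=\sum_{\ell\mid Dq}\sum_{n\ge1}\lambda_{f,\ell}(n)\overline{\lambda_{f',\ell}(n)}\,V\Big(\frac n{\ell^*}\Big),
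\end{equation}
where
\begin{equation}\label{eq:V}
V(r)=\frac1{2\pi i}\int_{(\sigma)}G(s)\frac{\Gamma(s+k-1)}{\Gamma(k)}(4\pi r)^{-s}\,ds\ll_\sigma\frac1k\Big(\frac kr\Big)^\sigma.
\end{equation}
Any $\sigma>0$ is allowed here, because $G$ is holomorphic for $\operatorname{Re}s>0$ and $G(\sigma+it)\ll_\sigma\exp(-t^2/2)$.

Now multiply \eqref{eq:orth} by $|F'(z)|^2/\omega_f$, where $F'=y^{k/2}f'$, and sum over $f'\in\mathcal B_k(\chi)$. The left side becomes $|F(z)|^2$. In the level case, the terms with $q\mid\ell n$ contribute $\ll\theta(1)q^{-1+\varepsilon}$, by \eqref{eq:HL} and \eqref{eq:V} with $\sigma=2$. In both cases, the terms with $\ell n>M^{1+\varepsilon}$ contribute $\ll\theta(1)M^{-1}$, on taking $\sigma$ large. In the remaining terms we apply \eqref{eq:AL} and the integral in \eqref{eq:V} with $s=\varepsilon+it$. This gives \eqref{eq:AFE} with $c_n(t)=n^{-s}\sum_{\ell\mid(n,D)}\ell^{1+2s}$.
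\end{proof}

\section{Reduction to a counting problem}
In this section we deduce both theorems from the following estimate.

\begin{proposition}\label{prop:count}
Let $H\ge\max(2,\hgt(z))$ and $1\le N_1,N_2\le HM$, and put $X=\sqrt{N_1N_2}$. Let $\mathcal Q$ be the set of $(\gamma_1,\gamma_2,\delta,e)\in R\times R\times J\times\mathbb N$ such that, with $n_i=\nr\gamma_i$,
\begin{gather}
N_i\le n_i<2N_i,\qquad|v(\gamma_i)|\le H\sqrt{N_i/K},\label{eq:C1}\\
|u(\delta)|\le HX/K,\qquad|v(\delta)|\le HX/\sqrt K,\qquad\nr(\gamma_1\gamma_2+\delta)=n_1n_2,\label{eq:C2}\\
e\mid(n_1,n_2),\qquad(e,q)=1,\qquad\gamma_1\gamma_2+\delta\in eR.\label{eq:C3}
\end{gather}
Then $\sum_{\mathcal Q}e\ll H^CM^\varepsilon X^2$ for an absolute constant $C$.
\end{proposition}

Fix an integer $k_0\ge\max(5,2C+1)$. Bounded weights contribute $O(1)$ to \eqref{eq:weight}. So for Theorem \ref{thm:weight} it is enough to treat $K\le k\le2K$ with $K\ge8k_0$.

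By \eqref{eq:spacing}, there are $\ll(U\hgt(z))^4$ elements of $\Gamma$ with $|u|\le U$. Thus \eqref{eq:pretrace} gives $\theta(1)\ll M\hgt(z)^4$, and $\sum^\flat\theta(1)^3\ll M^4\hgt(z)^{12}$. Apply Lemma \ref{lemma:AFE} to two of the three factors $|F(z)|^2$ of $|F(z)|^6$, and use Cauchy's inequality in $t$. In the level case we then add the principal character by positivity. Both theorems now follow if we show that
\begin{equation}\label{eq:S}
\mathcal S:=\fam\sum_{f\in\mathcal B_k(\chi)}|F(z)|^2\Big|\sum_{\substack{n\le M^{1+\varepsilon}\\(n,q)=1}}c_n\overline{\theta(n)}\lambda_f(n)\Big|^2\ll M^{4+\varepsilon}\hgt(z)^C
\end{equation}
for any bounded sequence $c_n$.

By \eqref{eq:Hecke}, the numbers $\overline{\theta(n)}\lambda_f(n)$ are real, and
\[
\mathcal S=\sum_{n_1,n_2}c_{n_1}\overline{c_{n_2}}\sum_{\substack{e\mid(n_1,n_2)\\(e,D)=1}}\ \fam\chi(e)\,\overline{\theta(n_1)\theta(n_2)}\,\theta\Big(\frac{n_1n_2}{e^2}\Big).
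\]
Expand the three factors by \eqref{eq:pretrace}, as sums over $\gamma_1,\gamma_2,\gamma_3$. Put
\[
\delta=e\gamma_3-\gamma_1\gamma_2,\qquad w_i=\frac{u(\gamma_i)}{\sqrt{\nr\gamma_i}},\qquad Z=\overline{w_1w_2}\,w_3.
\]
Note that $|w_i|\ge1$. The summand depends on $k$ and $\chi$ only through
\[
(k-1)^3Z^{-k}\,\chi(\sfa(e\gamma_3))\overline{\chi(\sfa(\gamma_1\gamma_2))}.
\]

In the level case, the sum over $\chi$ forces $\sfa(\delta)=0$. The elements $e\gamma_3$ and $\gamma_1\gamma_2$ have the same norm, which is prime to $q$, so \eqref{eq:modq} then gives $\delta\in J$. Also $|Z|^{-k}\ll(1+|Z-1|)^{-k_0}$.

In the weight case $\delta\in J$ automatically. Write $Z=\exp(\alpha+i\beta)$ with $\alpha\ge0$ and $|\beta|\le\pi$. The $j$-th derivative in $k$ of $h(k/K)(k-1)^3\exp(-\alpha k)$ is $\ll K^{3-j}\exp(-\alpha K/4)$. Poisson summation therefore gives
\[
\sum_kh(k/K)(k-1)^3Z^{-k}\ll\frac{K^4\exp(-\alpha K/4)}{(1+K|\beta|)^{k_0}}\ll\frac{K^4}{(1+K|Z-1|)^{k_0}}.
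\]
For the last step we used $1+K|Z-1|\le\exp(\alpha)(1+K\alpha)(1+K|\beta|)$ and $K\ge8k_0$. So in both cases
\begin{equation}\label{eq:Sbound}
\mathcal S\ll M^4\sum_{\substack{\gamma_1,\gamma_2,\gamma_3,e\\\delta\in J}}\frac e{n_1n_2}\,(1+K|Z-1|)^{-k_0}.
\end{equation}

Consider the terms with $N_i\le n_i<2N_i$ and $T/2<1+K|Z-1|\le T$. Since $1\le|w_i|\le|Z|$, we have
\[
\frac{|v(\gamma_i)|^2}{\nr\gamma_i}=|w_i|^2-1\le|Z|^2-1\le\frac{3T^2}K\qquad(i=1,2,3).
\]
Likewise
\[
|w_3-w_1w_2|\le\big|Z-|w_1w_2|^2\big|\le|Z-1|+(|Z|^2-1)\le4T^2/K.
\]
It follows from \eqref{eq:product} that $v(\delta)\ll T^2X/\sqrt K$, and that
\[
u(\delta)=\sqrt{n_1n_2}\,(w_3-w_1w_2)-v(\gamma_1)\overline{v(\gamma_2)}\ll T^2X/K.
\]
Thus Proposition \ref{prop:count} applies with $H\asymp T^2M^\varepsilon\hgt(z)$, and these terms contribute $\ll M^{4+\varepsilon}\hgt(z)^CT^{2C-k_0}$ to \eqref{eq:Sbound}. Summing over powers of two $N_1,N_2,T$ gives \eqref{eq:S}.

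\medskip
It remains to prove Proposition \ref{prop:count}. From now on $U\lesssim V$ means that $U\ll H^{O(1)}M^\varepsilon V$, with an absolute exponent of $H$. In particular, a nonzero integer of size $(HM)^{O(1)}$ has $\lesssim1$ divisors.

\section{Lattice points}
The two lemmas of this section are variants of the counts of quaternions in \cite{KS} and \cite{KNS}. We follow those papers in splitting off the trace and in using commutators. We give full proofs because we need the statements in this particular form.

\begin{lemma}\label{lemma:basis}
There are a basis $b_1,b_2,b_3$ of $R_0$ and numbers $B_j\gtrsim1$ with $B_1B_2B_3\asymp\sqrt M$, such that
\begin{equation}\label{eq:basis}
|u(b_j)|\le\sqrt M/B_j,\qquad|v(b_j)|\le\sqrt q/B_j.
\end{equation}
If $\nu=\sum x_jb_j$ satisfies $|u(\nu)|\le r\sqrt M$ and $|v(\nu)|\le r\sqrt q$, then $x_j\ll rB_j$. For $r\lesssim1$, this box contains $\lesssim1+r\sqrt M$ integer points.
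\end{lemma}

\begin{proof}
In the coordinates $(\operatorname{Im}u,v)$ the lattice $R_0$ has covolume $\asymp q$, independently of $z$. The cylinder $|u|\le\sqrt M$, $|v|\le\sqrt q$ has volume $\asymp q\sqrt M$. Take a reduced basis for the norm defined by this cylinder, and let $B_1^{-1}\le B_2^{-1}\le B_3^{-1}$ be the lengths of its members. Minkowski's theory gives \eqref{eq:basis}, the size of $B_1B_2B_3$, and the bound on $x_j$.

The commutator $b_1b_2-b_2b_1$ is a nonzero element of $J\cap R_0$. By \eqref{eq:product}, its size is $\ll\sqrt{qM}/(B_1B_2)$. Comparison with \eqref{eq:spacing} gives $B_1B_2\lesssim\sqrt M$, so $B_3\gtrsim1$. The last claim follows on expanding $\prod_j(1+rB_j)$.
\end{proof}

The lemma holds for any $K\ge1$. Its case $K=1$ shows that
\begin{equation}\label{eq:ball}
\#\{\nu\in R_0:\|\nu\|\le s\}\lesssim1+s\qquad(s\lesssim\sqrt q).
\end{equation}

For $\gamma\in R$ we write
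\begin{equation}\label{eq:split}
2\gamma=t+\nu,\qquad t=\tr\gamma\in\mz,\quad\nu=\gamma-\bar\gamma\in R_0,\qquad\text{so that}\quad4\nr\gamma=t^2+\nr\nu.
\end{equation}
Suppose $1\le N\lesssim M$. Among the $\gamma$ with $|u(\gamma)|\lesssim\sqrt N$ and $|v(\gamma)|\lesssim\sqrt{N/K}$, there are $\lesssim\sqrt N$ values of $t$. By Lemma \ref{lemma:basis} there are also $\lesssim\sqrt N$ values of $\nu$.

\begin{lemma}\label{lemma:rho}
Let $\rho(n)$ be the number of $\gamma\in R(n)$ with $|v(\gamma)|\le5H^2\sqrt{n/K}$. Then $\sum_{n\le N}\rho(n)^2\lesssim N$ for $N\le4HM$.
\end{lemma}

\begin{proof}
We may assume $N\ge1$. We count the solutions of $t^2+\nr\nu=t'^2+\nr\nu'$. If $\nr\nu\ne\nr\nu'$, then each of the $\lesssim N$ pairs $\nu,\nu'$ allows $\lesssim1$ pairs $t,t'$, by the divisor bound. Otherwise $t'=\pm t$, and the elements $\nu\pm\nu'$ are orthogonal. Put $s=\sqrt{N/K}\lesssim\sqrt q$. It is enough to show that there are $\lesssim\sqrt N$ orthogonal pairs $\alpha,\beta\in R_0$ with $|u|\lesssim\sqrt N$ and $|v|\lesssim s$.

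As $u(\alpha)$ and $u(\beta)$ are purely imaginary, orthogonality gives $|u(\alpha)u(\beta)|\le|v(\alpha)v(\beta)|\lesssim s^2$. By symmetry we may suppose $\|\alpha\|\lesssim s$. By \eqref{eq:modq} we have $2\sfa(\alpha)\sfa(\beta)=0$, so $\alpha\in J$ or $\beta\in J$. The points of $J\cap R_0$ are $\gtrsim\sqrt q$ apart, by \eqref{eq:spacing}. If $\alpha\in J$, there are therefore $\lesssim1$ choices for $\alpha$, and $\lesssim\sqrt N$ for $\beta$. If $\beta\in J$, there are $\lesssim1+\sqrt{N/q}$ choices for $\beta$, and $\lesssim1+s$ for $\alpha$ by \eqref{eq:ball}. The product is again $\lesssim\sqrt N$.
\end{proof}

\section{Plane sections}
All the degenerate cases of Proposition \ref{prop:count} will be handled by the following lemma.

\begin{lemma}\label{lemma:plane}
Let $\gamma_1,\gamma_2$ satisfy \eqref{eq:C1}. Let $\Pi\subset M_2(\mr)$ be a two-dimensional affine subspace on which the trace is constant. Then there are $\lesssim1$ elements $\delta\in J\cap\Pi$ satisfying \eqref{eq:C2}.
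\end{lemma}

\begin{proof}
Note that \eqref{eq:C2} implies $|u(\delta)|\lesssim q$. Suppose a line in $\Pi$ contains three solutions. Then the norm vanishes on its direction, so the differences of solutions on the line are nilpotent. By \eqref{eq:nilpotent}, their $u$-coordinates are $\gtrsim q$ apart. Hence every line in $\Pi$ contains $\lesssim1$ solutions.

We may now assume that there are three non-collinear solutions. Let $\delta_0$ be one of them. The lattice $\Lambda=J\cap(\Pi-\delta_0)\subset R_0$ has rank two, and the solutions are of the form $\delta_0+\alpha$, where $\alpha\in\Lambda$ and
\begin{equation}\label{eq:conic}
\nr\alpha+\langle\xi,\alpha\rangle=0,\qquad\xi=\gamma_1\gamma_2+\delta_0.
\end{equation}
In a reduced basis of $\Lambda$, this is an integral quadratic equation in two unknowns. By \eqref{eq:spacing} and \eqref{eq:C2}, its coefficients and unknowns have size $(HM)^{O(1)}$.

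Suppose first that the norm is nondegenerate on $\Lambda$. Completing squares turns \eqref{eq:conic} into $U^2-\Delta V^2=m$ with $\Delta\ne0$, in integers of size $(HM)^{O(1)}$. If $m\ne0$, such an equation has $O((|\Delta m|P)^\varepsilon)$ solutions with $|U|,|V|\le P$ (see for instance \cite[Lemma 3.5]{VW}). If $m=0$, the solutions lie on at most two lines.

Suppose next that the norm is degenerate on $\Lambda$. Then $\Lambda$ is orthogonal to a nonzero nilpotent element of $\Lambda$, of size $(HM)^{O(1)}$, and so $D=1$. Conjugate by a suitable $\sigma\in\Gamma^+$ and replace $z$ by $\sigma z=x_0+iy_0$. This leaves the $u$-coordinates unchanged, and $y_0\le H/q$. The elements of $\Lambda$ become $\alpha=\left(\begin{smallmatrix}r&s\\0&-r\end{smallmatrix}\right)$ with $r,s\in\mz$, and $|u(\alpha)|=|s+2rx_0|/2y_0$. Write $\xi=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. The integer $c$ is, up to sign, the pairing of $\xi$ with $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, so it has size $(HM)^{O(1)}$. Our conditions imply
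\begin{equation}\label{eq:parabola}
r(r+a-d)=-cs,\qquad|s+2rx_0|\lesssim1.
\end{equation}
Each $r$ allows $\lesssim1$ values of $s$. If $c=0$, there are at most two values of $r$. If $c\ne0$, then \eqref{eq:parabola} gives $|r(r+a-d-2cx_0)|\lesssim|c|$, which confines $r$ to two intervals of length $\lesssim\sqrt{|c|}$. Moreover $c\mid r(r+a-d)$, so some divisor of $c$ that is at least $\sqrt{|c|}$ divides $r$ or $r+a-d$. This leaves $\lesssim1$ values of $r$.
\end{proof}

\section{Proof of Proposition \ref{prop:count}}
Put $Y=X/\sqrt M$. Since $N_i\lesssim M$, we have
\begin{equation}\label{eq:Y}
Y\lesssim\min(\sqrt{N_1},\sqrt{N_2}),\qquad\text{and hence}\qquad Y^2\lesssim X\lesssim M.
\end{equation}

\subsection{Large $e$}
Consider the quadruples with $E<e\le2E$, where $E\ge Y$. Write $n_1=em_1$ and $n_2=em_2$. Then $\gamma_3=(\gamma_1\gamma_2+\delta)/e$ lies in $R(m_1m_2)$, and $m_1m_2\le4X^2/E^2\le4M$. By \eqref{eq:product}, $|v(\gamma_3)|\le5H^2\sqrt{m_1m_2/K}$. So these quadruples contribute at most
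\[
2E\sum_{e,m_1,m_2}\rho(em_1)\rho(em_2)\rho(m_1m_2)\lesssim E\Big(N_1\cdot N_2\cdot\frac{X^2}{E^2}\Big)^{1/2}=X^2.
\]
Here we used the inequality $\sum_{i,j,l}a_{ij}b_{il}c_{jl}\le\|a\|_2\|b\|_2\|c\|_2$, the divisor bound, and Lemma \ref{lemma:rho}. There are $\lesssim1$ dyadic values of $E$, so from now on we assume $e\le Y$.

\subsection{Degenerate quadruples}
Write $2\gamma_i=t_i+\nu_i$ as in \eqref{eq:split}. We describe $\delta$ by the coordinates
\[
\tau=\tr\delta,\qquad y_j=\langle b_j,\delta\rangle/q\qquad(j=1,2,3),
\]
which determine it. By \eqref{eq:modq}, $\tau\in q\mz$ and $y_j\in\mz$. By \eqref{eq:C2} and \eqref{eq:basis},
\begin{equation}\label{eq:ybounds}
|\tau|\lesssim q,\qquad|y_j|\lesssim Y/B_j.
\end{equation}
In particular $\tau$ takes $\lesssim1$ values. By \eqref{eq:C3},
\begin{equation}\label{eq:ycong}
qy_j\equiv-\langle b_j,\gamma_1\gamma_2\rangle\pmod e.
\end{equation}

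Suppose first that $\nu_1=0$. There are $\lesssim\sqrt{N_1}N_2$ such triples $(\gamma_1,\gamma_2,e)$. For each one, \eqref{eq:ybounds} and \eqref{eq:ycong} allow $\lesssim Y/e$ pairs $(\tau,y_1)$. Each pair allows $\lesssim1$ values of $\delta$, by Lemma \ref{lemma:plane}. The contribution to $\sum_{\mathcal Q}e$ is $\lesssim\sqrt{N_1}N_2Y\lesssim X^2$, by \eqref{eq:Y}. The case $\nu_2=0$ is the same.

Next suppose that $\nu_1,\nu_2\ne0$, but that one of the five numbers
\begin{equation}\label{eq:five}
y_1,\quad y_2,\quad y_3,\quad\langle\gamma_1,\delta\rangle,\quad\langle\gamma_2,\delta\rangle
\end{equation}
vanishes. Given $\gamma_1,\gamma_2,\tau$, this puts $\delta$ on one of five planes. By Lemma \ref{lemma:plane}, the contribution is
\[
\lesssim\sum_ee\,P_1(e)P_2(e),\qquad P_i(e)=\sum_{n\le2N_i,\ e\mid n}\rho(n).
\]
Cauchy's inequality and Lemma \ref{lemma:rho} give $\sum_eeP_i(e)^2\le2N_i\sum_{n\le2N_i}d(n)\rho(n)^2\lesssim N_i^2$. So this contribution is also $\lesssim X^2$.

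Call the remaining quadruples \emph{generic}. They have $e\le Y$ and $\nu_1,\nu_2\ne0$, and none of the numbers \eqref{eq:five} vanishes.

\subsection{Forgetting the traces}
By a \emph{frame} we mean a tuple $(\nu_1,\nu_2,\delta,e)$ that comes from at least one generic quadruple.

\begin{lemma}\label{lemma:frames}
The sum of $e$ over all frames is $\lesssim X^2$.
\end{lemma}

\begin{proof}
Fix $\nu_1,\nu_2,e$. By \eqref{eq:split} and \eqref{eq:C3} we have $t_i^2\equiv-\nr\nu_i\pmod e$. This congruence confines $t_i$ to
\[
\lesssim\sum_{d_i^2\mid(e,\nr\nu_i)}d_i
\]
classes modulo $2e$. A choice of classes determines $\gamma_1$ and $\gamma_2$ modulo $eR$, and hence the $y_j$ modulo $e$, by \eqref{eq:ycong}. The number of $\delta$ is then
\[
\lesssim\prod_j\Big(1+\frac Y{eB_j}\Big)\lesssim\frac{Y^2}{e^2},
\]
because $1\le Y/e\lesssim\sqrt M\asymp B_1B_2B_3$ and $B_j\gtrsim1$. Now multiply by $e$, and sum over the $e\le Y$ that are divisible by $[d_1,d_2]^2$. As $d_1d_2\le[d_1,d_2]^2$, the sum in the lemma is
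\[
\lesssim Y^2\sum_{\nu_1}\kappa(\nu_1)\sum_{\nu_2}\kappa(\nu_2),\qquad\kappa(\nu)=\#\{d\le\sqrt Y:d^2\mid\nr\nu\}.
\]
If $\nr\nu_i\ne0$, then $\kappa(\nu_i)\lesssim1$. If $\nr\nu_i=0$, then $\nu_i$ is nilpotent and $\|\nu_i\|=2|v(\nu_i)|\lesssim\sqrt q$. By \eqref{eq:nilpotent} this can only happen when $q\lesssim1$, and then \eqref{eq:ball} shows that there are $\lesssim1$ such $\nu_i$. Each of them has $\kappa(\nu_i)\le Y\lesssim\sqrt{N_i}$. Thus $\sum_{\nu_i}\kappa(\nu_i)\lesssim\sqrt{N_i}$, and the total is $\lesssim XY^2\lesssim X^2$.
\end{proof}

Given a frame, put $a_i=\langle\nu_i,\delta\rangle$ and $c=\langle\nu_1\nu_2,\delta\rangle+4\nr\delta$. The norm equation in \eqref{eq:C2} says that $\langle\gamma_1\gamma_2,\delta\rangle+\nr\delta=0$, that is,
\begin{equation}\label{eq:bilinear}
\tau t_1t_2+a_2t_1+a_1t_2+c=0.
\end{equation}
If $\tau\ne0$, we rewrite this as
\[
(\tau t_1+a_1)(\tau t_2+a_2)=a_1a_2-\tau c.
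\]
The factors on the left are $2\langle\gamma_i,\delta\rangle$, and they are nonzero for a generic quadruple. By the divisor bound, each frame with $\tau\ne0$ comes from $\lesssim1$ generic quadruples. Lemma \ref{lemma:frames} shows that these contribute $\lesssim X^2$.

\subsection{The case $\tau=0$}
Now $a_i=2\langle\gamma_i,\delta\rangle\ne0$, and \eqref{eq:bilinear} is linear. Let $g=(a_1,a_2)$. Two solutions $(t_1,t_2)$ with the same frame differ by $l(a_1,-a_2)/g$ for an integer $l$. Since $|t_i|\lesssim\sqrt{N_i}$,
\[
|l|\lesssim L:=\frac{g\sqrt X}{\sqrt{|a_1a_2|}}.
\]
From \eqref{eq:C3} we get
\begin{equation}\label{eq:divisible}
\bar\gamma_1\delta=\bar\gamma_1(\gamma_1\gamma_2+\delta)-n_1\gamma_2\in eR,\qquad\text{and similarly}\quad\delta\bar\gamma_2\in eR.
\end{equation}
Subtracting these relations for the two solutions shows that $(la_1/g)\delta$ and $(la_2/g)\delta$ lie in $eR$. Hence $l\delta\in eR$, and so $e$ divides $l\,m(\mathbf y)$, where $m(\mathbf y)=\gcd(y_1,y_2,y_3)$. Each frame therefore comes from
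\[
\lesssim1+L\,m(\mathbf y)/e
\]
generic quadruples. The term $1$ is covered by Lemma \ref{lemma:frames}.

For the second term, take the trace in \eqref{eq:divisible} to see that $e\mid a_1$. So $\nu_1,\nu_2,\delta$ leave $\lesssim1$ choices for $e$. Let $\mathbf x_i\in\mz^3$ be the coordinate vector of $\nu_i$ in the basis $(b_j)$, so that $a_i=q\,\mathbf x_i\cdot\mathbf y$. Let $r_i(\mathbf y,s)$ be the number of admissible $\nu_i$ with $\mathbf x_i\cdot\mathbf y=s$. What remains of $\sum_{\mathcal Q}e$ is
\begin{equation}\label{eq:remains}
\lesssim\sqrt X\sum_{\mathbf y}m(\mathbf y)\sum_{s_1,s_2\ne0}r_1(\mathbf y,s_1)r_2(\mathbf y,s_2)\frac{(s_1,s_2)}{\sqrt{|s_1s_2|}},
\end{equation}
where $\mathbf y$ runs over the vectors with $0<|y_j|\lesssim Y/B_j$. By Cauchy's inequality and the divisor bound, the inner sum is at most
\[
\sum_{n\ge1}\ \prod_{i=1}^2\Big(\sum_{s\ne0}\frac{r_i(\mathbf y,ns)}{\sqrt{|s|}}\Big)\lesssim\prod_{i=1}^2\Big(\sum_sr_i(\mathbf y,s)^2\Big)^{1/2}.
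\]
Let $\mathcal Z(\mathbf y)$ be the number of $\mathbf x\in\mz^3$ with $|x_j|\lesssim B_j$ and $\mathbf x\cdot\mathbf y=0$. Two vectors counted by the same $r_i(\mathbf y,s)$ differ by such an $\mathbf x$. Thus $\sum_sr_i(\mathbf y,s)^2\lesssim\sqrt{N_i}\,\mathcal Z(\mathbf y)$, and \eqref{eq:remains} is
\begin{equation}\label{eq:last}
\lesssim X\sum_{\mathbf y}m(\mathbf y)\mathcal Z(\mathbf y).
\end{equation}

Fix $m=m(\mathbf y)\lesssim Y$, and put $\mathbf y=m\mathbf y'$ and $P=Y/m$. We must count the solutions of
\[
x_1y_1'+x_2y_2'+x_3y_3'=0,\qquad|x_j|\lesssim B_j,\quad0<|y_j'|\lesssim P/B_j.
\]
Each product $x_jy_j'$ is $\lesssim P$. There are three possibilities.
\begin{itemize}
\item No $x_j$ vanishes. There are $\lesssim P^2$ choices for the three products, and the divisor bound gives $\lesssim P^2$ solutions.
\item Exactly one $x_j$ vanishes. There are $\lesssim P$ choices for the corresponding $y_j'$. By the divisor bound there are $\lesssim P$ choices for the other four variables.
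\item All $x_j$ vanish. There are $\lesssim P^3/\sqrt M\lesssim P^2$ choices for $\mathbf y'$.
\end{itemize}
Hence \eqref{eq:last} is $\lesssim X\sum_{m\lesssim Y}m(Y/m)^2\lesssim XY^2\lesssim X^2$. This completes the proof of Proposition \ref{prop:count}, and so of Theorems \ref{thm:weight} and \ref{thm:level}.

\section{Proofs of Corollaries \ref{cor:CM} and \ref{cor:norms}}
For Corollary \ref{cor:CM}, take $D=q=1$. Let $z_1,\dots,z_h$ be the CM points of the modular surface attached to the ideal classes of $E$. We use Waldspurger's formula \cite{Wa}, in the explicit form of \cite{MW} (see also \cite{No}). It states that, for $\psi\in\Psi_k$ and $f\in\mathcal B_k$, the central value is nonnegative and
\[
L(f\times\Theta_\psi,\tfrac12)\asymp_EL(\operatorname{sym}^2f,1)\,\Big|\sum_{j=1}^h\epsilon_jF(z_j)\Big|^2,
\]
where the $\epsilon_j$ depend on $\psi$ and have modulus $1$. The implied constants do not depend on $k$. Since $L(\operatorname{sym}^2f,1)\ll k^\varepsilon$ and $\#\Psi_k\le h$, the corollary follows from Theorem \ref{thm:weight} at the points $z_j$.

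For the first part of Corollary \ref{cor:norms}, integrate \eqref{eq:weight} against $\mu$ and apply Chebyshev's inequality. For the second part, the subharmonicity of $|f|^6$ bounds $|F(z)|^6$ by $O_k(1)$ times the integral of $|F|^6$ over the hyperbolic disc of radius $1$ about $z$. This disc maps to $\Gamma\backslash\mh$ with bounded multiplicity, because $\Gamma$ lies in a fixed cocompact group. Hence $\|F\|_\infty^6\ll q\|F\|_6^6$, where the $L^6$-norm is taken with the probability measure. Theorem \ref{thm:level} now gives $\sum_{\chi\ne\chi_0}\sum_f\|F\|_\infty^6\ll q^{3+\varepsilon}$, and the claim follows.

\end{document}
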